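\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{a4wide}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{thmi}{Theorem}
\newtheorem{cori}[thmi]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{question}{Question}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Sc}{\mathbb{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\inv}{^{-1}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\Sub}{Sub}
\DeclareMathOperator{\Int}{int}

\begin{document}

\title{Sharply $2$-transitive actions of Thompson's group $T$}
\author{Claude}
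\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Thompson's group $T$ has continuum many sharply $2$-transitive
actions on a countably infinite set. In particular, there is an infinite finitely
presented simple sharply $2$-transitive group, which answers a question of
Andr\'e and Tent. We also obtain a maximal subgroup of $T$ which is free and
malnormal.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

An action of a group $G$ on a set with at least two elements is \emph{sharply
$2$-transitive} if $G$ acts freely and transitively on the ordered pairs of
distinct points. A group with such an action is called sharply $2$-transitive.
The basic example is the affine group of a field. H.~Zassenhaus \cite{Za}
classified the finite sharply $2$-transitive groups. All of them are
\emph{split}, which means that they have a nontrivial abelian normal subgroup.

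Whether the infinite ones must split was unknown for decades, until E.~Rips,
Y.~Segev and K.~Tent \cite{RST} found counterexamples (see also the construction
of K.~Tent and M.~Ziegler \cite{TZ}). Non-split examples are now known in
characteristic $0$ (E.~Rips and K.~Tent \cite{RT}), in large odd characteristic
(M.~Amelio, S.~Andr\'e and K.~Tent \cite{AAT}), among linear groups (Y.~Glasner
and D.~Gulko \cite{GG}), and inside $\mathrm{SL}_3(\Z)$ (M.~Amelio and
S.~Andr\'e \cite{AA}). S.~Andr\'e and K.~Tent \cite{AT} constructed infinite
simple examples, and S.~Andr\'e and V.~Guirardel \cite{AG} then obtained finitely
generated simple ones.

These simple groups are limits of infinite sequences of extensions or quotients,
and such a process does not yield a finite presentation. Andr\'e and Tent asked
for finitely presented non-split examples, and for simple ones among them
\cite[Question 1.12]{AT}. J.~de la Nuez Gonz\'alez and R.~Sullivan \cite{NS}
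settled the first part with virtually free groups, and they point out that their
work leaves the second part open.

\begin{question}
Is there an infinite finitely presented simple group which is sharply
$2$-transitive?
\end{question}

We show that the oldest known infinite finitely presented simple group of circle
homeomorphisms has this property. Recall that Thompson's group $T$ consists of
the orientation-preserving piecewise affine homeomorphisms of $\R/\Z$ which
preserve the dyadic points, have finitely many breakpoints, all dyadic, and have
slopes which are powers of $2$.

\begin{thmi}[{see Thm.~\ref{thm:generic} and Cor.~\ref{cor:continuum}}]\label{thmi:main}
Thompson's group $T$ has continuum many pairwise non-conjugate sharply
$2$-transitive actions on a countably infinite set.
\end{thmi}

The group $T$ is simple and finitely presented \cite{CFP}, and even of type
$F_\infty$ \cite{Br}. So the question has a positive answer.

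\begin{cori}
There is an infinite simple sharply $2$-transitive group which is finitely
presented, and in fact of type $F_\infty$.
\end{cori}

A.~Le Boudec and N.~Matte Bon \cite{LBMB} proved that $T$ has no faithful
$3$-transitive action, so the degree of transitivity in Theorem \ref{thmi:main}
is the largest possible. Our actions are very different from the familiar
$2$-transitive action of $T$ on the dyadic points, as their point stabilizers
show. Let $w\in T$ be the rotation $x\mapsto x+\frac12$.

\begin{thmi}[{see Cor.~\ref{cor:free}}]
The group $T$ has a malnormal maximal subgroup $B$ which is free of infinite rank
and satisfies $T=B\sqcup BwB$.
\end{thmi}

The proofs rest on the following notion.

\begin{definition}\label{def:admissible}
A subgroup $B\le T$ is \textbf{wandering} if it is finitely generated and every
dyadic point has a neighborhood $V$ whose translates $bV$, $b\in B$, are pairwise
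disjoint. It is \textbf{admissible} if it is wandering, free, and malnormal in
$T$.
\end{definition}

Our use of Baire category comes from the work of P.~Fima, F.~Le Ma\^itre, J.~Melleray and
S.~Moon \cite{FLMM} on homogeneous actions on Urysohn spaces, which goes back to
J.~D.~Dixon \cite{Di}. They keep the group fixed and show by Baire category that a
generic action is as transitive as possible. Their density argument has two
steps: a finite configuration is moved into independent position, using a highly
core-free subgroup $\Sigma$, and the required partial map is then realized by a
transformation commuting with $\Sigma$. Ours has two similar steps, with the point
stabilizer as the generic object. Given an admissible subgroup $B$ and a pair of
points of $T/B$, let $\Sigma$ be the setwise stabilizer of the pair, which has
order $1$ or $2$. We put four intervals in independent position with respect to
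$B$, and choose a contraction $u\in T$ adapted to them and commuting with
$\Sigma$. We then enlarge $B$ so that $u$ carries a fixed base pair to the given
one. The two cases for $\Sigma$ are those of \cite{RST,TZ}. Enlarging a
stabilizer in this way is also the method of \cite{HO}, and the use of ping-pong
for this purpose appears in \cite{MS} and, for sharply $2$-transitive groups, in
\cite{GG}.

The main difficulty is to keep the stabilizer malnormal in the whole of $T$.
Ping-pong does not give this, because an element of $T$ is not determined by its
restriction to an interval. We therefore give $u$ a marker, namely one very large
jump of its derivative. Sums of jumps along orbits are classical conjugacy
invariants of piecewise affine maps (see \cite{Min,Mat}), so a conjugacy between
two words in $u$ has to match their markers. The forward and backward halves of
these sums then determine the conjugating element on the entire circle.

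Section \ref{sec:prelim} collects the facts we need about $T$ and about jumps.
In Section \ref{sec:wandering} we study wandering subgroups and construct the
marked contractions. Section \ref{sec:extension} contains the extension theorem
for admissible subgroups, from which the results above are deduced in Section
\ref{sec:actions}.

\section{Preliminaries}\label{sec:prelim}

A subgroup $B$ of a group $G$ is \textbf{malnormal} if $B\cap gBg\inv=\{1\}$ for
all $g\notin B$. Equivalently, no nontrivial element of $G$ fixes two points of
$G/B$. Hence if $B$ is malnormal and $G=B\sqcup BwB$ for some $w\in G$, then $G$
acts sharply $2$-transitively on $G/B$.

\subsection{Thompson's group $T$}

We write $\Sc=\R/\Z$ and $\D=\Z[\frac12]/\Z$. The \textbf{depth} $d(x)$ of a
point $x\in\D$ is the least $n\ge0$ such that $2^nx=0$. A \textbf{standard
interval} of depth $n\ge1$ is a closed arc $[k2^{-n},(k+1)2^{-n}]$ with $k\in\Z$.
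We say that $f\in T$ is \textbf{standard on} a standard interval $K$ if it maps
$K$ affinely onto a standard interval. We use two basic facts (see \cite{CFP}).
\begin{itemize}
\item Every $f\in T$ is standard on all standard intervals of large enough depth.
\item Between any two closed arcs with dyadic endpoints there is an
orientation-preserving piecewise affine homeomorphism with dyadic breakpoints
whose slopes are powers of $2$. We call such a map a \emph{dyadic map}.
\end{itemize}

Suppose that $f$ is standard on an interval $K$ of depth $k$, and that $fK$ has
depth $k'$. If $x$ is a dyadic point in the interior of $K$, then
$d(fx)-k'=d(x)-k\ge1$. In particular,
\begin{equation}\label{eq:depth}
d(fx)\ge2\quad\text{and}\quad d(fx)\ge d(x)-k.
\end{equation}

The next lemma is well known.

\begin{lemma}\label{lem:involutions}
Every involution of $T$ is conjugate in $T$ to $w$.
\end{lemma}

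\begin{proof}
An involution $j\in T$ preserves the orientation, so it has no fixed point and it
exchanges the arcs $[0,x]$ and $[x,1]$, where $x=j(0)$. Pick a dyadic map
$\varphi\colon[0,x]\to[0,\frac12]$. Let $c$ be equal to $\varphi$ on $[0,x]$ and
to $w\varphi j$ on $[x,1]$. Then $c\in T$ and $cj=wc$.
\end{proof}

\subsection{Jumps and conjugacy}

The \textbf{jump} of $f\in T$ at $x\in\D$ is the integer
\[
\delta_f(x)=\log_2f'_+(x)-\log_2f'_-(x),
\]
where $f'_+$ and $f'_-$ are the right and left derivatives. It is nonzero exactly
when $x$ is a breakpoint of $f$. The chain rule gives
\begin{equation}\label{eq:cocycle}
\delta_{fg}(x)=\delta_f(gx)+\delta_g(x),\qquad
\delta_{f\inv}(fx)=-\delta_f(x).
\end{equation}
We put $\norm f=\max_x|\delta_f(x)|$, so that $\norm{fg}\le\norm f+\norm g$.

\begin{remark}\label{rem:break}
If $f\in T\setminus\{1\}$ is the identity on some nontrivial arc, then $f$ fixes
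one of its breakpoints, namely an endpoint of a maximal such arc.
\end{remark}

Call $f\in T$ \textbf{aperiodic} if all its orbits in $\D$ are infinite. In that
case each orbit meets the breakpoints of $f$ only finitely many times, and we may
define
\[
\delta_f^+(x)=\sum_{n\ge0}\delta_f(f^nx),\qquad
\delta_f^-(x)=\sum_{n<0}\delta_f(f^nx),\qquad
\mu_f(x)=\delta_f^+(x)+\delta_f^-(x).
\]

\begin{lemma}\label{lem:conj}
Let $\gamma\in T$ be aperiodic, let $f\in T$ and put $\gamma'=f\gamma f\inv$.
For every $x\in\D$ we have
\[
\delta_f(x)=\delta^+_\gamma(x)-\delta^+_{\gamma'}(fx)
=\delta^-_{\gamma'}(fx)-\delta^-_\gamma(x).
\]
In particular, $\mu_{\gamma'}(fx)=\mu_\gamma(x)$.
\end{lemma}

\begin{proof}
Applying \eqref{eq:cocycle} to $\gamma'f=f\gamma$ at the point $\gamma^nx$, we
get
\[
\delta_{\gamma'}(\gamma'^{\,n}fx)-\delta_\gamma(\gamma^nx)
=\delta_f(\gamma^{n+1}x)-\delta_f(\gamma^nx).
\]
Since $\delta_f(\gamma^nx)=0$ for $|n|$ large, the right-hand side sums to
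$-\delta_f(x)$ over $n\ge0$ and to $\delta_f(x)$ over $n<0$.
\end{proof}

\section{Wandering subgroups and marked contractions}\label{sec:wandering}

\subsection{Basic properties of wandering subgroups}

For $B\le T$, let $\Omega(B)$ be the set of points of $\Sc$ which have a
neighborhood with pairwise disjoint $B$-translates. This set is open and
$B$-invariant, and $B$ acts freely on it. A finitely generated subgroup $B$ is
wandering exactly when $\D\subseteq\Omega(B)$.

\begin{lemma}\label{lem:basic}
Let $B\le T$ be wandering. The following hold.
\begin{enumerate}
\item Any two points $x,y\in\Omega(B)$ have neighborhoods $V$ and $W$ such that,
for $b\in B$, the set $bV$ meets $W$ only if $bx=y$.
\item We have $\sup_{b\in B}\norm b<\infty$.
\item Let $F\subseteq T$ be finite. Every $x\in\D$ has a neighborhood $V$ such
that all elements of $FBF$ are standard on all standard intervals contained in
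$V$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Choose open arcs $V'\ni x$ and $W'\ni y$, each with pairwise disjoint
translates. Choose smaller arcs $V\ni x$ and $W\ni y$ whose closures lie in $V'$
and $W'$. By disjointness, for every $\eta>0$ the arcs $bV'$ and $b\inv W'$ both
have length less than $\eta$ for all but finitely many $b$. Take $\eta$ smaller
than the length of $V'$ and than the distance from $W$ to $\Sc\setminus W'$. If
$bV$ met $W$ for such a $b$, we would have $bV'\subseteq W'$. Then
$V'\subseteq b\inv W'$, contrary to the choice of $\eta$. So $bV$ meets $W$ for
only finitely many $b$, and shrinking $V$ and $W$ removes those with $bx\ne y$.

(2) Let $S$ be a finite symmetric generating set of $B$, and let
$b=s_n\cdots s_1$ be a shortest word for $b$. For $x\in\D$, the points
$x_i=s_i\cdots s_1x$ are distinct because $B$ acts freely on $\D$. By
\eqref{eq:cocycle},
\[
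|\delta_b(x)|\le\sum_{i=1}^n|\delta_{s_i}(x_{i-1})|
\le\sum_{s\in S}\sum_{y\in\D}|\delta_s(y)|,
\]
and the last sum is finite.

(3) Choose $k$ such that the elements of $S\cup F$ are standard on all standard
intervals of depth at least $k$. If $V$ is a small arc around $x$ and $f\in F$,
then the arcs $bfV$ are pairwise disjoint, so only finitely many of them are
longer than $2^{-k}$. After shrinking $V$, we may assume that $V$ and all the
arcs $bfV$ have length at most $2^{-k}$. Let $K\subseteq V$ be standard. Then $f$
is standard on $K$, and by induction on the length of $b$ so is $bf$. The
interval $bfK$ has depth at least $k$, so every element of $F$ is standard on it.
\end{proof}

\subsection{Intervals in independent position}

The results of this subsection play the role that high core-freeness has in
\cite{FLMM}. The first one says that an element outside $B$ cannot be assembled
from pieces of elements of $B$.

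\begin{lemma}\label{lem:separate}
If $B$ is wandering and $g\in T\setminus B$, then $gx\notin Bx$ for some
$x\in\D$.
\end{lemma}

\begin{proof}
Suppose that $gx\in Bx$ for all $x\in\D$. Fix $x\in\D$ and write $gx=bx$ with
$b\in B$. Apply Lemma \ref{lem:basic}(1) to $x$ and $gx$, and shrink $V$ so that
$gV\subseteq W$. If $v\in V$ is dyadic and $gv=b'v$ with $b'\in B$, then $b'V$
meets $W$. Hence $b'x=bx$ and $b'=b$. By continuity, $g=b$ near $x$.

So $g$ agrees with an element of $B$ near each dyadic point. The same is true of
$f=b\inv g$, which is nontrivial and is the identity near $x$. By Remark
\ref{rem:break}, $f$ fixes one of its breakpoints $e$. The element of $B$ which
agrees with $f$ near $e$ fixes $e$, so it is trivial. Then $e$ is not a
breakpoint of $f$, a contradiction.
\end{proof}

\begin{proposition}\label{prop:position}
Let $B$ be wandering and let $F\subseteq T$ be finite. Let $a_1,a_2,c_1,c_2\in T$
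satisfy $a_1B\ne a_2B$ and $c_1B\ne c_2B$. There are standard intervals $J$ and
$I$, of depth at least $2$, such that:
\begin{enumerate}
\item the arcs $ba_i\inv J$ and $bc_i\inv I$, for $b\in B$ and $i\in\{1,2\}$, are
pairwise disjoint and contained in $\Omega(B)$;
\item every element of $FBF\inv$ is standard on $J$ and on $I$.
\end{enumerate}
\end{proposition}

\begin{proof}
Lemma \ref{lem:separate}, applied to $a_2\inv a_1$, gives $q\in\D$ such that
$a_1\inv q$ and $a_2\inv q$ lie in distinct $B$-orbits. In the same way we get
$p_0\in\D$ such that $c_1\inv p_0$ and $c_2\inv p_0$ lie in distinct $B$-orbits.
By Lemma \ref{lem:basic}(1), this remains true for all dyadic $p$ near $p_0$. A
small neighborhood of $c_i\inv p_0$ contains at most one point of each $B$-orbit.
We can therefore choose $p$ so that the four points $a_1\inv q$, $a_2\inv q$,
$c_1\inv p$, $c_2\inv p$ lie in four distinct orbits. By parts (1) and (3) of
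Lemma \ref{lem:basic}, any sufficiently deep standard intervals $J\ni q$ and
$I\ni p$ are as required.
\end{proof}

\subsection{Equivariant contractions with a marker}

From now on, $\eps$ denotes a sign, identified with $\pm1$. Let $\Sigma$ be
either $\{1\}$ or $\{1,w\}$, and let $J$ and $I$ be standard intervals of depth
at least $2$. Consider the open sets
\[
R_+=\Sigma\cdot\Int J,\qquad R_-=\Sigma\cdot\Int I.
\]

\begin{proposition}\label{prop:contraction}
Given integers $n_0$ and $N_0$, there are positive integers $n>n_0$ and $N>N_0$,
an element $u\in T$ commuting with $\Sigma$, and an arc $[m,m']$ with dyadic
endpoints, such that the following hold for both signs $\eps$. Here
$Z_\eps=R_\eps\cap u^{-\eps}R_{-\eps}$.
\begin{enumerate}
\item[(U1)] $u^\eps$ maps $\Sc\setminus R_\eps$ into $R_{-\eps}$.
\item[(U2)] All breakpoints of $u^\eps$ lie in $Z_\eps$.
\item[(U3)] If $x\in\D\setminus R_\eps$ and $d(x)\ge2$, then
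$d(u^\eps x)=d(x)+n$.
\item[(U4)] $\delta_u=N$ on $\Sigma m$, and $|\delta_u|<N$ elsewhere.
\item[(U5)] The arc $[m,m']$ lies in $Z_+$, the map $u$ is affine on it, and $m'$
is a breakpoint of $u$.
\end{enumerate}
\end{proposition}

\begin{proof}
We first treat the case $\Sigma=\{1\}$. Here we allow $J$ and $I$ to have depth
$1$, and we prove (U3) for $d(x)\ge1$.

Choose a nonempty open arc $O_\eps$ with dyadic endpoints whose closure lies in
$R_\eps$. Let $C_\eps=\Sc\setminus O_\eps$, and identify $C_\eps$ with an
interval in $[0,2]$. If $n$ is large, there are integers $\kappa_\eps$ such that
the map $A_\eps(x)=2^{-n}(x+\kappa_\eps)$ sends $C_\eps$ into $O_{-\eps}$. The
closed arcs $C_+$ and $A_-(C_-)$ are disjoint, and so are $A_+(C_+)$ and $C_-$.
Filling in with two dyadic maps, we obtain $u_0\in T$ which equals $A_+$ on $C_+$
and $A_-\inv$ on $A_-(C_-)$. The two closed arcs that we filled in lie in the
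closure of $O_+$ and are mapped into the closure of $O_-$. They contain all
breakpoints of $u_0$. So $u_0$ satisfies (U1), (U2) and (U3).

Inside one of these two arcs, pick an open arc $L$ on which $u_0$ is affine. Take
an even integer $N>\max(N_0,\norm{u_0})$. For a small enough power $\eta$ of $2$,
the arc $L$ contains two consecutive arcs $[m'',m]$ and $[m,m']$ with dyadic
endpoints, of lengths $2^{N/2}\eta$ and $\eta$. Let $k\in T$ have slope
$2^{-N/2}$ on the first arc and slope $2^{N/2}$ on the second, and be the
identity elsewhere. Its jumps at $m''$, $m$, $m'$ are $-N/2$, $N$, $-N/2$. Then
$u=u_0k$ satisfies (U1) to (U5).

Now let $\Sigma=\{1,w\}$. Apply the first case to the images of $J$ and $I$ under
the double covering $x\mapsto2x$, obtaining $\bar u\in T$. Let $u$ be a lift of
$\bar u$, so that $2u(x)=\bar u(2x)$, and let $[m,m']$ be a lift of the marked
arc. Then $u$ belongs to $T$ and commutes with $w$, and
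$\delta_u(x)=\delta_{\bar u}(2x)$. Since $d(2x)=d(x)-1$ for $x\ne0$, all five
properties pass to $u$.
\end{proof}

We call $m_+=m$ and $m_-=um$ the \textbf{markers} of $u$ and $u\inv$, and we put
$m'_+=m'$ and $m'_-=um'$. Note that $Z_-=uZ_+$. By \eqref{eq:cocycle}, the jump
of $u^\eps$ equals $\eps N$ on $\Sigma m_\eps$ and has absolute value less than
$N$ elsewhere. Property (U5) holds for $u^\eps$ and the arc
$[m_\eps,m'_\eps]\subseteq Z_\eps$.

\section{Extensions of admissible subgroups}\label{sec:extension}

This section is devoted to the following result.

\begin{theorem}\label{thm:extension}
Let $B\le T$ be admissible, let $g\in T$, and let $\Phi$ be a finite subset of
$T\setminus B$. There is an admissible subgroup $B'$ which contains $B$ as a free
factor, is disjoint from $\Phi$, and satisfies $g\in B'\cup B'wB'$.
\end{theorem}

If $g\in B\cup BwB$ we take $B'=B$, so we assume that $g\notin B\cup BwB$. We
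first define $B'$. The theorem will then follow from \eqref{eq:link} and Lemmas
\ref{lem:wandering}, \ref{lem:avoid} and \ref{lem:malnormal}.

\subsection{The construction}

Put $a_1=1$ and $a_2=w$. As $B$ is torsion-free, $a_1B\ne a_2B$. There are two
cases.

\textbf{Case 1: no element of $T$ exchanges the points $B$ and $gB$ of $T/B$.}
We put $\Sigma=\{1\}$, $c_1=1$ and $c_2=g$.

\textbf{Case 2: some $j\in T$ exchanges $B$ and $gB$.} Then $j\in gB$, and
$j^2=1$ by malnormality. By Lemma \ref{lem:involutions}, we can write
$j=c\inv wc$ with $c\in T$. We put $\Sigma=\{1,w\}$, $c_1=c$ and $c_2=wc$.

In both cases $c_1\inv c_2\in gB$. The two pairs
\[
\Pi_+=\{a_1B,a_2B\},\qquad\Pi_-=\{c_1B,c_2B\}
\]
are $\Sigma$-invariant, and they have the following properties.
\begin{enumerate}
\item[(P1)] No element of $T$ maps $\Pi_-$ onto $\Pi_+$.
\item[(P2)] The setwise stabilizer of $\Pi_-$ in $T$ is $\Sigma$.
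\end{enumerate}
Indeed, (P1) holds because $w$ exchanges the two points of $\Pi_+$ and
$g\notin BwB$. Property (P2) follows from the case distinction, since the
pointwise stabilizer of $\Pi_-$ is trivial.

Let $F=\Sigma\{a_1,a_2,c_1,c_2\}$ and $H=FBF\inv$. The set $H$ is symmetric,
contains $B$, $FB$ and $BF\inv$, and satisfies $\Sigma H\Sigma=H$. Choose $J$ and
$I$ by Proposition \ref{prop:position}, and define $R_\pm$ as above. Every $h\in
H$ is standard on the $\Sigma$-translates of $J$ and $I$. In particular,
\begin{equation}\label{eq:nobreak}
\text{no element of $H$ has a breakpoint in $R_+\cup R_-$.}
\end{equation}
By Lemma \ref{lem:basic}(2), the jumps of the elements of $H$ are uniformly
bounded. So Proposition \ref{prop:contraction} provides $u$, $n$ and $N$ such
that
\begin{equation}\label{eq:choices}
n>D,\qquad N>\norm h\quad\text{for all }h\in H\cup\Phi,
\end{equation}
where $D$ is the larger of the depths of $J$ and $I$.

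A \textbf{letter} is a pair $\lambda=(\eps,i)$, where $\eps$ is a sign, and where
$i\in\{1,2\}$ in Case 1 and $i=1$ in Case 2. We write $\bar\lambda=(-\eps,i)$,
$t_{(+,i)}=a_i$ and $t_{(-,i)}=c_i$. In both cases:
\begin{enumerate}
\item[(P3)] The map $(\sigma,\lambda)\mapsto\sigma t_\lambda B$, defined for
$\sigma\in\Sigma$ and $\lambda$ of sign $\eps$, is a bijection onto $\Pi_\eps$.
\end{enumerate}
For a letter $\lambda$ of sign $\eps$, put
\[
y_\lambda=t_{\bar\lambda}\inv u^\eps t_\lambda,\qquad
E_\lambda=t_\lambda\inv R_\eps .
\]
Then $y_{\bar\lambda}=y_\lambda\inv$. We let $B'$ be the group generated by $B$
and the elements $y_\lambda$.

The group $B'$ contains $c_1\inv u$ and $c_2\inv uw$; in Case 2 these two
elements coincide, because $u$ commutes with $w$. Since
$(c_1\inv u)\,w\,(c_2\inv uw)\inv=c_1\inv c_2\in gB$, we have
\begin{equation}\label{eq:link}
g\in B'wB'.
\end{equation}

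By Proposition \ref{prop:position}(1), the sets $b\overline{E_\lambda}$, indexed
by the pairs $(b,\lambda)$ with $b\in B$, are pairwise disjoint compact subsets
of $\Omega(B)$. By (U1),
\begin{equation}\label{eq:pingpong}
y_\lambda(\Sc\setminus E_\lambda)\subseteq E_{\bar\lambda}.
\end{equation}
A word $b_ky_{\lambda_k}\cdots b_1y_{\lambda_1}b_0$ with $b_j\in B$ is
\textbf{reduced} if $b_j\ne1$ whenever $1\le j<k$ and
$\lambda_{j+1}=\bar\lambda_j$. Every element of $B'$ is represented by a reduced
word, and in a reduced word we have
\begin{equation}\label{eq:reduced}
b_jE_{\bar\lambda_j}\cap E_{\lambda_{j+1}}=\emptyset\qquad(1\le j<k).
\end{equation}

\subsection{The new subgroup is free and wandering}

\begin{lemma}\label{lem:wandering}
The group $B'$ is wandering. It is the free product of $B$ and of the free group
on the elements $y_\lambda$ with $\lambda$ positive.
\end{lemma}

\begin{proof}
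Call $x\in\D$ \emph{terminal} if $y_\lambda bx\in E_{\bar\lambda}$ for every
letter $\lambda$ and every $b\in B$.

We claim that every $B'$-orbit in $\D$ contains a terminal point. If not, there
is an infinite sequence of dyadic points $x_0,x_1,\dots$ with
\[
x_{j+1}=y_{\lambda_j}b_jx_j\notin E_{\bar\lambda_j},\qquad b_j\in B.
\]
Let $\eps_j$ be the sign of $\lambda_j$. By \eqref{eq:pingpong} we have
$b_jx_j\in E_{\lambda_j}$, so the point $z_j=t_{\lambda_j}b_jx_j$ lies in
$R_{\eps_j}$. The point $v_j=u^{\eps_j}z_j=t_{\bar\lambda_j}x_{j+1}$ lies outside
$R_{-\eps_j}$. It is the image of $z_{j+1}$ under
$t_{\bar\lambda_j}b_{j+1}\inv t_{\lambda_{j+1}}\inv\in H$. By \eqref{eq:depth}, we
get $d(v_j)\ge2$ and $d(v_j)\ge d(z_{j+1})-D$. Now (U3), applied to
$u^{-\eps_j}$ at $v_j$, gives
\[
d(z_j)=d(v_j)+n>d(z_{j+1}).
\]
This cannot hold for all $j$, which proves the claim.

Let $x$ be terminal. By Lemma \ref{lem:basic}(1) and compactness, $x$ has a
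neighborhood $V$ with pairwise disjoint $B$-translates which meets only finitely
many of the sets $b\inv\overline{E_\lambda}$. These sets are closed and disjoint,
so after shrinking $V$ it meets at most one of them. As $x$ is terminal and
$E_{\bar\lambda}$ is open, we can shrink $V$ again so that
\begin{equation}\label{eq:terminal}
y_\lambda bV\subseteq E_{\bar\lambda}
\end{equation}
for the corresponding pair $(b,\lambda)$. For all other pairs,
\eqref{eq:terminal} follows from \eqref{eq:pingpong}.

Let $\beta=b_ky_{\lambda_k}\cdots y_{\lambda_1}b_0$ be a reduced word with
$k\ge1$. Suppose that $v$ and $\beta v$ both lie in $V$. Put $v_0=v$ and
$v_j=y_{\lambda_j}b_{j-1}v_{j-1}$, so that $\beta v=b_kv_k$. By
\eqref{eq:terminal}, \eqref{eq:reduced} and \eqref{eq:pingpong}, we have
$v_j\in E_{\bar\lambda_j}$ for $1\le j\le k$. Applying \eqref{eq:terminal} to the
point $\beta v$, we find
\[
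b_{k-1}v_{k-1}=y_{\bar\lambda_k}b_k\inv\beta v\in E_{\lambda_k}.
\]
If $k\ge2$, this contradicts \eqref{eq:reduced}. If $k=1$, then $V$ meets both
$b_0\inv E_{\lambda_1}$ and $b_1E_{\bar\lambda_1}$, contrary to its choice.

Thus $\beta V\cap V=\emptyset$. In particular $\beta\ne1$, which gives the free
product decomposition. It also follows that $x\in\Omega(B')$, and the claim then
yields $\D\subseteq\Omega(B')$.
\end{proof}

So $B'$ is free and acts freely on $\D$, and all its nontrivial elements are
aperiodic.

\begin{lemma}\label{lem:avoid}
Every $\beta\in B'\setminus B$ satisfies $\norm\beta\ge N$. In particular, $B'$
is disjoint from $\Phi$.
\end{lemma}

\begin{proof}
Expanding a reduced word for $\beta$, we get
$\beta=h_ku^{\eps_k}\cdots h_1u^{\eps_1}h_0$ with $k\ge1$ and all $h_j$ in $H$.
By \eqref{eq:reduced}, the set $h_jR_{-\eps_j}$ is disjoint from $R_{\eps_{j+1}}$
for $1\le j<k$. Follow the point $x=h_0\inv m_{\eps_1}$ through this product. We
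have $\delta_{h_0}(x)=0$, by \eqref{eq:nobreak} applied to $h_0\inv$. The factor
$u^{\eps_1}$ contributes the jump $\eps_1N$ and sends $m_{\eps_1}$ into
$R_{-\eps_1}$. From then on, each $h_j$ is applied at a point of $R_{-\eps_j}$,
and each $u^{\eps_j}$ at a point outside $R_{\eps_j}$. By \eqref{eq:nobreak} and
(U2), there is no further jump. Hence $\delta_\beta(x)=\eps_1N$. The last
assertion follows from \eqref{eq:choices}.
\end{proof}

\subsection{Conjugacies between chains}

\begin{definition}
Let $(\eps_j,h_j)_{j\in\Z}$ be a sequence of period $k\ge1$, where the $\eps_j$
are signs and $h_j\in H$. Define $P_j\in T$, for $j\in\Z$, by $P_0=1$ and
$P_{j+1}=h_ju^{\eps_j}P_j$. The sequence is a \textbf{chain} with
\textbf{product} $\gamma=P_k$ if $\gamma$ is aperiodic and
\[
h_jR_{-\eps_j}\cap R_{\eps_{j+1}}=\emptyset\quad\text{for all }j\in\Z.
\]
\end{definition}

Shifting the indices of a chain by $j$ gives a chain with product
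$P_j\gamma P_j\inv$. For $x\in\D$, we let $\Delta_j(x)$ be the jump of
$h_ju^{\eps_j}$ at $P_jx$. By \eqref{eq:cocycle},
\begin{equation}\label{eq:sums}
\delta_{P_l}=\sum_{0\le j<l}\Delta_j\quad(l\ge0),\qquad
\delta_{P_l}=-\sum_{l\le j<0}\Delta_j\quad(l<0).
\end{equation}
In the same way, $\delta_\gamma^+=\sum_{j\ge0}\Delta_j$ and
$\delta_\gamma^-=\sum_{j<0}\Delta_j$.

\begin{lemma}\label{lem:chain}
For every chain and every $x\in\D$, the following hold.
\begin{enumerate}
\item At most one of the numbers $\Delta_j(x)$ is nonzero.
\item If $P_jx\in\Sigma m_{\eps_j}$, then $\Delta_j(x)=\eps_jN$. Otherwise
$|\Delta_j(x)|<N$.
\item If $x\notin R_{\eps_0}$, then $\delta^+_\gamma(x)=0$. If $x\in R_{\eps_0}$,
then $\delta^-_\gamma(x)=0$.
\item If $x\in Z_{\eps_0}$, then $\mu_\gamma(x)=\delta_{u^{\eps_0}}(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $x_j=P_jx$ and $v_j=u^{\eps_j}x_j$, so that
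$\Delta_j(x)=\delta_{u^{\eps_j}}(x_j)+\delta_{h_j}(v_j)$. By (U1), (U2) and
\eqref{eq:nobreak}, each index $j$ falls into one of three cases.
\begin{itemize}
\item $x_j\notin R_{\eps_j}$. Then $v_j\in R_{-\eps_j}$, so $\Delta_j(x)=0$ and
$x_{j+1}\notin R_{\eps_{j+1}}$.
\item $x_j\in Z_{\eps_j}$. Again $v_j\in R_{-\eps_j}$, so
$\Delta_j(x)=\delta_{u^{\eps_j}}(x_j)$ and $x_{j+1}\notin R_{\eps_{j+1}}$.
\item $x_j\in R_{\eps_j}\setminus Z_{\eps_j}$. Then
$\Delta_j(x)=\delta_{h_j}(v_j)=-\delta_{h_j\inv}(x_{j+1})$. This has absolute
value less than $N$, and it vanishes if $x_{j+1}\in R_{\eps_{j+1}}$.
\end{itemize}
It follows that $\{j\colon x_j\in R_{\eps_j}\}$ is an initial segment of $\Z$,
and that $\Delta_j(x)$ can be nonzero only when $j$ is its largest element. The
four statements follow from this and from the values of $\Delta_j(x)$ listed
above.
\end{proof}

The next proposition is the main step towards malnormality.

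\begin{proposition}\label{prop:rigidity}
Let $(\eps_j,h_j)$ and $(\eps'_j,h'_j)$ be chains with products $\gamma$ and
$\gamma'$, and let $f\in T$ satisfy $f\gamma f\inv=\gamma'$.
\begin{enumerate}
\item For every $j\in\Z$ there is $l\in\Z$ such that $\eps'_l=\eps_j$ and
$P'_lfP_j\inv\in\Sigma$.
\item If $f\in\Sigma$ and $\eps'_0=\eps_0$, then $\eps'_1=\eps_1$ and
$h'_0f\in\Sigma h_0$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Let $\eps=\eps_j$ and $x=P_j\inv m_\eps$. By Lemmas \ref{lem:conj} and
\ref{lem:chain}, we have $\mu_{\gamma'}(fx)=\mu_\gamma(x)=\eps N$. By Lemma
\ref{lem:chain} again, there is $l$ such that $\eps'_l=\eps$ and
$P'_lfx\in\Sigma m_\eps$. Shifting the two chains replaces $f$ by
$P'_lfP_j\inv$, so we may assume that $j=l=0$ and $fm_\eps\in\Sigma m_\eps$. For
$\sigma\in\Sigma$, the sequence $(\eps'_i,\sigma h'_i\sigma\inv)$ is a chain with
product $\sigma\gamma'\sigma\inv$. We may therefore replace $f$ by $\sigma f$ and
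assume that $fm_\eps=m_\eps$. We shall prove that $f=1$.

Let $L=[m_\eps,m'_\eps]\subseteq Z_\eps$. By Lemma \ref{lem:chain}(4) and (U5),
both $\mu_\gamma$ and $\mu_{\gamma'}$ vanish in the interior of $L$ and are
nonzero at $m'_\eps$. Now $f$ preserves the orientation, fixes $m_\eps$, and
satisfies $\mu_{\gamma'}\circ f=\mu_\gamma$. Hence $fm'_\eps=m'_\eps$ and $fL=L$.
For dyadic $z\in L$, both $z$ and $fz$ lie in $R_\eps$, so Lemmas \ref{lem:conj}
and \ref{lem:chain}(3) give
\[
\delta_f(z)=\delta^-_{\gamma'}(fz)-\delta^-_\gamma(z)=0.
\]
Thus $f$ is affine on $L$, and so it is the identity on $L$.

If $f\ne1$, then $f$ fixes one of its breakpoints $e$, by Remark \ref{rem:break}.
Lemma \ref{lem:conj} gives
\[
\delta_f(e)=\delta^+_\gamma(e)-\delta^+_{\gamma'}(e)
=\delta^-_{\gamma'}(e)-\delta^-_\gamma(e).
\]
By Lemma \ref{lem:chain}(3), the first difference vanishes if $e\notin R_\eps$,
and the second one vanishes if $e\in R_\eps$. So $\delta_f(e)=0$, a
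contradiction.

(2) Apply (1) with $j=1$. We get $l\in\Z$ and $\tau\in\Sigma$ with
$\eps'_l=\eps_1$ and
\[
P'_l=\tau P_1f\inv=hu^{\eps_0},\qquad\text{where }h=\tau h_0f\inv\in H.
\]
It suffices to show that $l=1$, since then $h'_0=h$. The jump of $hu^{\eps_0}$
equals that of $u^{\eps_0}$ on $Z_{\eps_0}$, and elsewhere it is a jump of $h$.
Hence $|\delta_{P'_l}(x)|\ge N$ if and only if $x\in\Sigma m_{\eps_0}$.

At $x=m_{\eps_0}$, the only nonzero term among the $\Delta'_i(x)$ is
$\Delta'_0(x)$. As $\delta_{P'_l}(x)\ne0$, formula \eqref{eq:sums} shows that
$l\ge1$. Suppose that $l\ge2$, and consider $x=(P'_1)\inv m_{\eps'_1}$. Then
$\Delta'_1(x)=\eps'_1N$, so $|\delta_{P'_l}(x)|=N$ and $x\in\Sigma m_{\eps_0}$.
But then $\Delta'_0(x)$ is nonzero too, contrary to Lemma \ref{lem:chain}(1).
\end{proof}

\subsection{The new subgroup is malnormal}

\begin{lemma}\label{lem:malnormal}
The subgroup $B'$ is malnormal in $T$.
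\end{lemma}

\begin{proof}
Let $\beta,\beta'\in B'\setminus\{1\}$ and $f\in T$ satisfy
$f\beta f\inv=\beta'$. We must show that $f\in B'$. We are free to conjugate
$\beta$ and $\beta'$ by elements of $B'$, as this only changes $f$ within
$B'fB'$. So we may assume that each of them either lies in $B$, or is a
\emph{cyclically reduced} word
\[
b_{k-1}y_{\lambda_{k-1}}\cdots b_0y_{\lambda_0}.
\]
By this we mean that $k\ge1$ and that $b_j\ne1$ whenever
$\lambda_{j+1}=\bar\lambda_j$, with indices taken modulo $k$.

If $\beta$ is such a word, let $\eps_j$ be the sign of $\lambda_j$ and put
$h_j=t_{\lambda_{j+1}}b_jt_{\bar\lambda_j}\inv\in H$. Then
\[
h_ju^{\eps_j}=t_{\lambda_{j+1}}\,b_jy_{\lambda_j}\,t_{\lambda_j}\inv .
\]
By \eqref{eq:reduced}, the sequence $(\eps_j,h_j)$ is a chain. Its product is
$t_{\lambda_0}\beta t_{\lambda_0}\inv$, and shifting the chain corresponds to
permuting the word cyclically. By Lemmas \ref{lem:chain} and \ref{lem:conj}, the
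function $|\mu_\beta|$ takes the value $N$.

If instead $\beta\in B$, then $\mu_\beta(x)$ is the jump of $\beta^{2r}\in H$ at
$\beta^{-r}x$ for large $r$, so $|\mu_\beta|<N$ everywhere. By Lemma
\ref{lem:conj}, the elements $\beta$ and $\beta'$ are therefore of the same kind.
If both lie in $B$, then $f\in B$ because $B$ is malnormal.

Assume that both are cyclically reduced, and use primes for the data of $\beta'$.
After replacing $\beta$ and $\beta'$ by cyclically reduced conjugates of their
inverses if necessary, we may assume that $\beta$ contains a positive letter. The
element $t_{\lambda'_0}ft_{\lambda_0}\inv$ conjugates the product of the first
chain to that of the second. We apply Proposition \ref{prop:rigidity}(1) at a
positive letter of $\beta$, and permute both words cyclically. This reduces us to
the situation where
\[
\eps_0=\eps'_0=+\quad\text{and}\quad
\sigma:=t_{\lambda'_0}ft_{\lambda_0}\inv\in\Sigma .
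\]
If $\sigma=1$ and $\lambda'_0=\lambda_0$, then $f=1$ and we are done. We show
that the alternative is impossible.

In that alternative, (P3) says that $t_{\bar\lambda_0}B$ and
$\sigma\inv t_{\bar\lambda'_0}B$ are the two points of $\Pi_-$. By Proposition
\ref{prop:rigidity}(2), we have $\eps'_1=\eps_1$ and $h_0=\tau h'_0\sigma$ for
some $\tau\in\Sigma$. From the definitions of $h_0$ and $h'_0$ we get
\[
h_0\cdot t_{\bar\lambda_0}B=t_{\lambda_1}B,\qquad
h_0\cdot\sigma\inv t_{\bar\lambda'_0}B=\tau t_{\lambda'_1}B .
\]
Both images lie in $\Pi_{\eps_1}$, so $h_0\Pi_-=\Pi_{\eps_1}$. By (P1) we must
have $\eps_1=-$, and then $h_0\in\Sigma$ by (P2). Hence $h_0R_-=R_-$. But the
definition of a chain requires $h_0R_{-\eps_0}=h_0R_-$ to be disjoint from
$R_{\eps_1}=R_-$. This contradiction ends the proof.
\end{proof}

This completes the proof of Theorem \ref{thm:extension}.

\section{Sharply $2$-transitive actions of $T$}\label{sec:actions}

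Let $\Sub(T)\subseteq\{0,1\}^T$ be the compact metrizable space of subgroups of
$T$. Let $\mathcal K$ be the closure in $\Sub(T)$ of the set of admissible
subgroups. It is nonempty, since the trivial subgroup is admissible.

\begin{theorem}\label{thm:generic}
The set
\[
O=\{B\in\mathcal K\colon T=B\cup BwB\}
\]
is a dense $G_\delta$ in $\mathcal K$. For every $B\in O$, the set $T/B$ is
infinite and $T$ acts on it sharply $2$-transitively.
\end{theorem}

\begin{proof}
For $g\in T$, the set $O_g=\{B\in\mathcal K\colon g\in B\cup BwB\}$ is open in
$\mathcal K$. Consider a nonempty basic open subset of $\mathcal K$, consisting
of the subgroups which contain a finite set $\Phi_0$ and avoid a finite set
$\Phi$. It contains an admissible subgroup, so by Theorem \ref{thm:extension} it
meets $O_g$. Thus each $O_g$ is dense, and $O=\bigcap_gO_g$ is a dense $G_\delta$
by Baire's theorem.

Being malnormal and being torsion-free are closed conditions in $\Sub(T)$, so
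every $B\in\mathcal K$ has both properties. In particular $w\notin B$. If
$B\in O$, then $T=B\sqcup BwB$, and the action on $T/B$ is sharply
$2$-transitive. This action is faithful and $T$ is infinite, so $T/B$ is
infinite.
\end{proof}

\begin{remark}\label{rem:notfg}
No admissible subgroup $B$ belongs to $O$. Indeed, the function $\norm\cdot$ is
bounded on $B\cup BwB$ by Lemma \ref{lem:basic}(2), and it is unbounded on $T$ by
Proposition \ref{prop:contraction}.
\end{remark}

\begin{corollary}\label{cor:continuum}
The group $T$ has continuum many pairwise non-conjugate sharply $2$-transitive
actions on a countably infinite set.
\end{corollary}

\begin{proof}
An isolated point of $\mathcal K$ is admissible, so by Remark \ref{rem:notfg} no
point of $O$ is isolated in $\mathcal K$. A countable subset of $O$ is therefore
meager. Hence $O$ is an uncountable Polish space, and it has the cardinality of
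the continuum. Finally, the actions on $T/B_1$ and $T/B_2$ are conjugate only if
$B_1$ and $B_2$ are conjugate, and each conjugacy class of subgroups is
countable.
\end{proof}

\begin{corollary}\label{cor:free}
Every admissible subgroup of $T$ is contained in a malnormal maximal subgroup $B$
which is free of infinite rank and satisfies $T=B\sqcup BwB$.
\end{corollary}

\begin{proof}
Enumerate $T=\{g_1,g_2,\dots\}$. Starting from the given subgroup $B_0$, Theorem
\ref{thm:extension} yields admissible subgroups $B_0\le B_1\le\cdots$, each a
free factor of the next, with $g_i\in B_i\cup B_iwB_i$. Their union $B$ is free
and belongs to $O$. By Remark \ref{rem:notfg}, it differs from every $B_i$, so it
is not finitely generated. It is maximal because $2$-transitive actions are
primitive.
\end{proof}

In all these actions the involutions have no fixed point, that is, the
characteristic is $2$. This cannot be avoided for $T$, so a finitely presented
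simple example in another characteristic would require a different group.

\begin{proposition}
In every sharply $2$-transitive action of $T$, the involutions have no fixed
point.
\end{proposition}

\begin{proof}
Suppose otherwise. By Lemma \ref{lem:involutions}, every involution then fixes
exactly one point. We first recall why distinct involutions fix distinct points.
Let $j$ and $j'$ be involutions fixing $x$, let $y\ne x$, and let $f\in T$ map
$(y,jy)$ to $(y,j'y)$. Both $fjf\inv$ and $j'$ exchange $y$ and $j'y$, so they
are equal. Hence $f$ fixes $x$ as well as $y$, so that $f=1$ and $j=j'$.

Now choose short arcs $K$ and $K'$ such that $K$, $wK$, $K'$, $wK'$ are pairwise
disjoint, and nontrivial elements $k,k'\in T$ supported in $K$ and $K'$
respectively. The element $kwkw$ is nontrivial, and it commutes with the two
distinct involutions $w$ and $k'wk'^{-1}$. It therefore fixes two points, a
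contradiction.
\end{proof}

\end{document}
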